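# Tight welfare guarantees for uniform-price and generalized second-price auctions under uncertainty

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case equilibrium welfare of two standard auctions under arbitrary priors. The Bayesian price of anarchy of the generalized second-price auction, with bids at most values, is exactly $e/(e-1)\approx1.582$. The best previous upper bound was $2.927$. For the uniform-price auction with submodular bidders and an arbitrary joint prior on valuations and supply, the price of anarchy is exactly $2.146\ldots$ in undominated strategies and exactly $2.255\ldots$ under no-overbidding. The best previous upper bound was $3.146$, for independent valuations and fixed supply. We also show that uniform pricing has a strictly worse Bayesian welfare guarantee than pay-as-bid pricing, even with undominated bids, independent valuations and fixed supply.

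## 1. Introduction

The uniform-price auction and the generalized second-price auction (GSP) are the usual practical extensions of the second-price auction to several items. Neither is truthful. The *price of anarchy* (PoA) measures the resulting loss. It is the supremum, over instances and equilibria, of the ratio of expected optimal welfare to expected equilibrium welfare. Overbidding must be restricted, since otherwise this ratio is unbounded already for one item.

### Previous results

**Uniform price.** Markakis and Telelis [8] proved that pure Nash equilibria in undominated strategies have PoA $e/(e-1)$. For Bayes–Nash equilibria with independent valuations they gave an upper bound of about $4$. De Keijzer, Markakis, Schäfer and Telelis [3] improved this to $3.1462$ under the weaker no-overbidding assumption. They also proved an upper bound of $e/(e-1)$ for the pay-as-bid auction. Birmpas, Markakis, Telelis and Tsikiridis [1] showed that the pure PoA under no-overbidding is approximately $2.1885$.

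**GSP.** The Bayesian upper bound of $8$ due to Paes Leme and Tardos [9] was improved by Lucier and Paes Leme [7]. Caragiannis et al. [2] reduced it to $2.927$, allowing correlated values and quality factors. They also proved an upper bound of $2.310$ for mixed Nash and coarse correlated equilibria under complete information. The best lower bound we know of for Bayes–Nash equilibria is their pure-equilibrium bound of $1.259$.

**Coarse correlated equilibria.** Kroll, Schäfer and Tsikiridis [6] recently obtained tight bounds for complete-information coarse correlated equilibria, with no-overbidding imposed only in expectation. The bounds are $2.310$ for GSP and $2.1885$ for the uniform-price auction with single price–quantity bids. These results do not settle the Bayesian questions.

### New results

Section 2 gives the definitions.

**Theorem 1.** *Every conservative equilibrium of GSP satisfies $\mathbb E[\mathrm{SW}]\ge(1-1/e)\,\mathbb E[\mathrm{OPT}]$. The constant is best possible, already for pure Bayes–Nash equilibria with finite priors. The same guarantee holds for every greedy polymatroid auction whose payments lie between zero and the bid.*

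Define $A>0$ and $B>2$ by
$$A=1+\ln(1+A),\qquad (B-1)\ln\frac{B-1}{B-2}=2 .$$
Numerically, $A\approx2.1462$ and $B\approx2.2550$.

**Theorem 2.** *Consider the uniform-price auction with submodular bidders and an arbitrary joint prior on valuations and supply.*

*(a) The PoA of conservative equilibria is exactly $A$. So is the PoA of equilibria in undominated bids.*

*(b) The PoA of no-overbidding equilibria is exactly $B$.*

*Both lower bounds hold for pure Bayes–Nash equilibria with finite priors.*

**Theorem 3.** *Consider the uniform-price auction with fixed, known supply and undominated bids.*

*(a) Under complete information, the PoA of mixed Nash equilibria and of correlated equilibria is exactly $e/(e-1)$.*

*(b) With independent private valuations, the PoA is strictly greater than $e/(e-1)$, already for three bidders.*

*(c) With correlated valuations, the PoA is at least $A_0\approx1.8414$, the positive root of $A_0+e^{-A_0}=2$.*

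The table compares these results with earlier bounds. Decimals are rounded.

| Setting | Previously | Here |
|---|---|---|
| GSP, Bayes–Nash | $[1.259,\ 2.927]$ | $=e/(e-1)$ |
| GSP, mixed Nash | $\le2.310$ | $\le e/(e-1)$ |
| Uniform price, undominated, general prior | $\ge e/(e-1)$ | $=2.146$ |
| Uniform price, no-overbidding, general prior | $\ge2.188$ | $=2.255$ |
| Uniform price, undominated, independent valuations, fixed supply | $[e/(e-1),\ 3.146]$ | $(e/(e-1),\ 2.146]$ |
| Uniform price, no-overbidding, independent valuations, fixed supply | $[2.188,\ 3.146]$ | $[2.188,\ 2.255]$ |
| Uniform price, undominated, mixed Nash | $[e/(e-1),\ 3.146]$ | $=e/(e-1)$ |

Theorem 1 is tight in the Bayesian model of [2]. The matching examples for Theorem 2 use a random supply that is correlated with the valuations. We do not determine the exact Bayesian constants for fixed supply.

### Method

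The earlier Bayesian bounds use deviations that discard the equilibrium bid. We instead use
$$b\ \longmapsto\ \max(b,\ t\cdot\text{value}),\qquad 0<t<1 .$$
The deviator keeps everything she already wins, so we only need to account for the part of her optimal allocation that she misses. The bids blocking that part can be charged to the *misallocated* part of the equilibrium outcome.

Several ingredients come from earlier work. Proportional deviations weighted by $1/(1-t)$ are standard [2, 3, 11], and the smoothness definition in [11] permits deviations that depend on a player's own action. Integrals of threshold bids are used in [4]. Separating correctly allocated from misallocated welfare appears in [8] for pure equilibria and in [5] for first-price auctions.

## 2. Model

A random state specifies the valuations and the environment, such as the supply or the quality factors. Its distribution is arbitrary. Each bidder's information includes her own valuation and her own bid, and may include other signals. Utility is value minus payment.

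A random bid profile is an **equilibrium** if no bidder can increase her expected utility by replacing her bid with a function of her information. This covers pure and mixed Bayes–Nash equilibria, as well as correlated equilibria. In our examples, strategies are pure and each bidder observes only her valuation.

We write SW for the total value of the auction's allocation and OPT for the largest feasible total value in the same state. We assume $\mathbb E[\mathrm{OPT}]<\infty$. Ties are broken by a fixed priority order on the bidders. We write $z^+=\max(z,0)$.

### Greedy polymatroid auctions and GSP

Let $f$ be a monotone submodular function on sets of bidders, with $f(\emptyset)=0$. An allocation $x\ge0$ is feasible if $\sum_{i\in S}x_i\le f(S)$ for all $S$.

Bidder $i$ has a value $v_i\ge0$ and a quality factor $\gamma_i\ge0$, and she bids $b_i\ge0$. Put $V_i=\gamma_iv_i$, and call $s_i=\gamma_ib_i$ her *score*. Bidders are ranked by score. If $P_i$ is the set ranked above $i$, she receives
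$$x_i=f(P_i\cup\{i\})-f(P_i).$$
This is worth $V_ix_i$ to her, and she pays an amount in $[0,s_ix_i]$. A bid is **conservative** if $b_i\le v_i$.

GSP with click rates $\alpha_1\ge\alpha_2\ge\dots\ge0$ is the case $f(S)=\alpha_1+\dots+\alpha_{|S|}$, with bidder $i$ paying $x_i$ times the next score.

### The uniform-price auction

There are at least two bidders. The supply $k\in\{1,\dots,\bar k\}$ is part of the state, and *fixed supply* means $k=\bar k$ always.

Bidder $i$ has marginal values $m_i(1)\ge\dots\ge m_i(\bar k)\ge0$ and valuation $v_i(x)=\sum_{j\le x}m_i(j)$. She submits marginal bids $b_i(1)\ge\dots\ge b_i(\bar k)\ge0$. The $k$ highest marginal bids win, and every unit is sold at the highest losing bid.

A bid is **conservative** if $b_i(j)\le m_i(j)$ for all $j$. It satisfies the weaker **no-overbidding** condition if $\sum_{j\le x}b_i(j)\le v_i(x)$ for all $x$. It is **undominated** if no other bid does at least as well for every supply and all opposing bids, and sometimes strictly better.

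For $j\le k$, let $\tau_i(j)$ be the $(k-j+1)$-st highest marginal bid of the other bidders. Bidder $i$ wins a $j$-th unit exactly when $b_i(j)$ outranks that bid.

## 3. The generalized second-price auction

### 3.1 The upper bound in Theorem 1

Put $\theta=1-1/e$, so that
$$\int_0^\theta\frac{t}{1-t}\,dt=1-\theta .$$
In each state, let $x$ be the equilibrium allocation and $x^*$ an optimal allocation. Let $y_i(z)$ be the allocation of bidder $i$ if her score alone is changed to $\max(s_i,z)$. Submodularity gives $y_i(z)\ge x_i$.

**Lemma 4.** *For every state and bid profile,*
$$\sum_i\int_0^\infty\big(x_i^*-y_i(z)\big)^+dz\ \le\ \sum_i s_i\,(x_i-x_i^*)^+ .$$

*Proof.* Fix $z>0$ different from all scores, and let $U=\{i:s_i>z\}$. Then $\sum_{i\in U}x_i=f(U)$. We have $y_i(z)=x_i$ for $i\in U$, and $y_i(z)=f(U\cup\{i\})-f(U)$ for $i\notin U$.

Let $T=\{i\notin U:x_i^*>y_i(z)\}$. Feasibility and submodularity give
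$$\sum_{i\in U\cup T}x_i^*\le f(U\cup T)\le\sum_{i\in U}x_i+\sum_{i\in T}y_i(z).$$
Hence $\sum_{i\notin U}(x_i^*-y_i(z))^+\le\sum_{i\in U}(x_i-x_i^*)$. Adding $\sum_{i\in U}(x_i^*-x_i)^+$ to both sides gives
$$\sum_i\big(x_i^*-y_i(z)\big)^+\le\sum_{i:\,s_i>z}(x_i-x_i^*)^+ .$$
Integrate over $z$. ∎

Let $I_i$ be the indicator of the event $b_i<\theta v_i$.

**Lemma 5.** *In equilibrium, every bidder $i$ satisfies*
$$\mathbb E\int_0^{\theta V_i}\big(y_i(z)-x_i\big)\,dz\ \le\ (1-\theta)\,\mathbb E[I_iV_ix_i].$$

*Proof.* Fix $t\in[0,\theta]$ and consider the deviation to $\max(b_i,tv_i)$. It changes the bid only on the event $E_t=\{b_i<tv_i\}$. On that event, the new utility is at least $(1-t)V_iy_i(tV_i)$ and the old utility is at most $V_ix_i$. The equilibrium condition therefore gives
$$(1-t)\,\mathbb E\big[\mathbf 1_{E_t}V_i\,(y_i(tV_i)-x_i)\big]\le t\,\mathbb E[\mathbf 1_{E_t}V_ix_i].$$
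Outside $E_t$ we have $y_i(tV_i)=x_i$. Also $\mathbf 1_{E_t}\le I_i$. Thus
$$\mathbb E\big[V_i\,(y_i(tV_i)-x_i)\big]\le\frac t{1-t}\,\mathbb E[I_iV_ix_i].$$
Integrate over $t\in[0,\theta]$ and substitute $z=tV_i$. ∎

For every $z$,
$$(x_i^*-x_i)^+\le\big(y_i(z)-x_i\big)+\big(x_i^*-y_i(z)\big)^+ .$$
Integrate this over $z\in[0,\theta V_i]$, sum over $i$, and apply both lemmas:
$$\theta\,\mathbb E\sum_iV_i(x_i^*-x_i)^+\le\mathbb E\sum_i\Big[(1-\theta)I_iV_ix_i+s_i(x_i-x_i^*)^+\Big].$$
Now add $\theta\,\mathbb E\sum_iV_i\min(x_i,x_i^*)$ to both sides. Since $x_i=\min(x_i,x_i^*)+(x_i-x_i^*)^+$, we obtain
$$\theta\,\mathbb E[\mathrm{OPT}]\le\mathbb E\sum_i\Big[\big(\theta V_i+(1-\theta)I_iV_i\big)\min(x_i,x_i^*)+\big(s_i+(1-\theta)I_iV_i\big)(x_i-x_i^*)^+\Big].$$

The first coefficient is at most $V_i$. So is the second: if $I_i=1$ then $s_i\le\theta V_i$, and if $I_i=0$ then $s_i\le V_i$ because the bid is conservative. The right side is therefore at most $\mathbb E\sum_iV_ix_i=\mathbb E[\mathrm{SW}]$. ∎

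### 3.2 The lower bound in Theorem 1

We adapt Syrgkanis's correlated-value example for the first-price auction [10]. The added ingredient is a small group of bidders who form a ladder of bids. The ladder makes GSP behave like a first-price auction for the main group, and its members are themselves best-responding.

Fix positive integers $N$ and $G$. Put $r=e^{1/G}$ and $\beta_j=1-r^{-j}$ for $0\le j\le G$. Draw $J\in\{0,\dots,G\}$ with $\Pr[J\le j]=r^{j-G}$. Then
$$\Pr[J\le j]\,(1-\beta_j)=\frac1e\quad(j\ge0),\qquad \Pr[J=j]\,(1-\beta_j)=d:=\frac{1-1/r}{e}\quad(j\ge1).\tag{1}$$

There are $N+G$ slots with click rate $1$, and all quality factors are $1$. The bidders, in decreasing tie-breaking priority, are:

- $N$ *main* bidders, each with value $1$ and bid $0$;
- *ladder* bidders $g_1,\dots,g_G$, where $g_j$ has value $1$ and bids $\beta_j$;
- $N+G+1$ *weak* bidders, each with value $\beta_J$ and bidding truthfully.

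**Equilibrium.** A weak bidder who wins a slot always has another weak bidder ranked below her. She pays at least her value, so she cannot improve on her current utility of zero.

Suppose a bidder with value $1$ bids in $[\beta_l,\beta_{l+1})$, where $\beta_{G+1}=\infty$. She wins exactly when $J\le l$. If $l=0$, her expected utility is at most $1/e$.

A main bidder currently earns $1/e$. If she deviates with $l\ge1$, then $g_l$ is ranked below her. She pays at least $\beta_l$ and earns at most $1/e$, by (1).

Ladder bidder $g_j$ currently pays $\max(\beta_{j-1},\beta_J)$ when she wins, so she earns $1/e+d$. If she deviates with $l>j$, then $g_l$ is ranked below her and she earns at most $1/e$. If $1\le l\le j$, some other bidder bids $\beta_{l-1}$. She then pays at least $\max(\beta_{l-1},\beta_J)$ when she wins, and earns at most $1/e+d$.

**Welfare.** We have $\mathrm{OPT}=N+G$. When $J\ge1$, at least $N$ slots go to weak bidders. By (1), the expected loss is at least $NGd$. Let $N\to\infty$ and then $G\to\infty$. Since $Gd\to1/e$, the fraction of welfare lost approaches $1/e$. This completes the proof of Theorem 1. ∎

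The same example works with publicly known values and uncertain quality factors. Give each weak bidder value $1$, bid $1$ and quality factor $\beta_J$.

## 4. Upper bounds for the uniform-price auction

We first record two facts about dominance. The first is essentially Lemma 1 of [8].

**Lemma 6.** *Fix a bidder with marginal values $m$.*

*(i) Replacing a bid $a$ by the coordinatewise minimum $\min(a,m)$ never decreases her utility. Every undominated bid is conservative.*

*(ii) For $1\le q\le\bar k$, the bid $b=(m(1),\dots,m(q),0,\dots,0)$ is undominated.*

*Proof.* (i) Let $(x,p)$ and $(x',p')$ be her quantity and the price before and after the replacement. Then $x'\le x$ and $p'\le p$. For $x'<j\le x$, her $j$-th bid was lowered to $m(j)$ and now loses, so $m(j)\le p'\le p$. Hence
$$v(x)-xp\le v(x')-x'p\le v(x')-x'p' .$$
If $a(j)>m(j)$, the first inequality is strict when the supply is $\bar k$ and the opposing bids all equal some $z\in(m(j),a(j))$.

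(ii) By (i), it suffices to show that each conservative $a\ne b$ is sometimes strictly worse than $b$. Take supply $\bar k$, and let $j$ be the largest index with $a(j)\ne b(j)$.

If $j>q$, let the opponents place $\bar k-q$ bids above $m(1)$ and bid zero otherwise. Both $a$ and $b$ win $q$ units. The price is $0$ under $b$ and $a(q+1)>0$ under $a$.

If $j\le q$, let the opponents place $\bar k-j$ bids above $m(1)$, one bid $z\in(a(j),m(j))$, and zeros otherwise. Then $b$ earns $v(j)-jz$, while $a$ earns at most $v(j-1)-(j-1)a(j)$. The former is larger when $z$ is close to $a(j)$. ∎

By (i), it makes no difference whether deviations are unrestricted or are required to be conservative or non-overbidding.

Fix a no-overbidding equilibrium with allocation $x$. Put $w_i=m_i(x_i)$, with $w_i=0$ if $x_i=0$. Note that $x_iw_i\le v_i(x_i)$. For $c>1$, define
$$M(c)=c\int_0^{1/c}\frac t{1-t}\,dt=c\ln\frac c{c-1}-1 .$$

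**Lemma 7.** *For every bidder $i$ and every fixed $q\in\{0,\dots,\bar k\}$,*
$$\mathbb E\sum_{x_i<j\le\min(q,k)}\big(m_i(j)-c\,\tau_i(j)\big)^+\le M(c)\,\mathbb E\big[x_iw_i\mathbf 1\{x_i<q\}\big].$$

*Proof.* Drop the index $i$ and fix $t\in[0,1/c]$. Replace $b(j)$ by $\max(b(j),t\,m(j))$ for each $j\le q$. The new bid vector is non-increasing. Let her quantity and the price change from $(x,p)$ to $(x',p')$, where $x'\ge x$.

If $x\ge q$, only winning bids are raised and the outcome is unchanged. If $x<q$, there are two cases.

- If $x'=x$, the same bids lose, so $p'\le\max(p,t\,m(x+1))$. Her payment rises by at most $txw$.
- If $x'>x$, her last winning bid is $t\,m(x')$, so $p'\le t\,m(x')$. Her entire new payment is at most $txw+t\sum_{x<j\le x'}m(j)$.

In every case, her utility changes by at least
$$(1-t)\sum_{x<j\le x'}m(j)-t\,xw\,\mathbf 1\{x<q\}.$$
She wins unit $j\le\min(q,k)$ whenever $t\,m(j)>\tau(j)$. The equilibrium condition therefore gives
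$$\mathbb E\sum_{x<j\le\min(q,k)}m(j)\,\mathbf 1\{t\,m(j)>\tau(j)\}\le\frac t{1-t}\,\mathbb E\big[xw\,\mathbf 1\{x<q\}\big].$$
Multiply by $c$ and integrate over $t\in[0,1/c]$, using $c\int_0^{1/c}m\,\mathbf 1\{tm>\tau\}\,dt=(m-c\tau)^+$. ∎

Let $x^*$ be an optimal allocation of all $k$ units, and let
$$D=\{(i,j):x_i^*<j\le x_i\}$$
be the set of misallocated units. Then $|D|=\sum_i(x_i^*-x_i)^+$.

Suppose $x_i<x_i^*$. The numbers $\tau_i(j)$ for $x_i<j\le x_i^*$ are the $x_i^*-x_i$ lowest winning bids of the other bidders. Every bid indexed by $D$ is also a winning bid of another bidder, and $|D|\ge x_i^*-x_i$. So the average of these thresholds is at most the average bid indexed by $D$. Summing over $i$ gives
$$\sum_i\sum_{x_i<j\le x_i^*}\tau_i(j)\le\sum_{(i,j)\in D}b_i(j).$$
We also have
$$\mathrm{OPT}-\mathrm{SW}=\sum_i\sum_{x_i<j\le x_i^*}m_i(j)-\sum_{(i,j)\in D}m_i(j).$$
Let $q_i$ be constants with $q_i\ge x_i^*$ in every state. Using $m\le(m-c\tau)^+ +c\tau$ and Lemma 7, we conclude that
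$$\mathbb E[\mathrm{OPT}-\mathrm{SW}]\le M(c)\,\mathbb E\sum_ix_iw_i\mathbf 1\{x_i<q_i\}+\mathbb E\sum_{(i,j)\in D}\big(c\,b_i(j)-m_i(j)\big).\tag{2}$$
All three upper bounds follow from (2).

**Upper bound in Theorem 2(a).** Take $q_i=\bar k$. The first sum in (2) is at most SW. For conservative bids, the second is at most $(c-1)\,\mathrm{SW}$. So the PoA is at most $c+M(c)$. For $c=1+1/A$,
$$c+M(c)=\frac1A+\frac{A+1}{A}\ln(1+A)=\frac{1+(A+1)(A-1)}A=A.\qquad∎$$

**Upper bound in Theorem 2(b).** Take $q_i=\bar k$ and $c=B-1$, so that $M(c)=1$. Consider a bidder with $x_i\ge1$ who has $d_i$ units in $D$. These units carry her $d_i$ lowest winning bids. By no-overbidding, those bids sum to at most $(d_i/x_i)\,v_i(x_i)$. Each of these units has marginal value at least $w_i$. Her contribution to the second sum in (2) is therefore at most
$$\frac{d_i}{x_i}\big(c\,v_i(x_i)-x_iw_i\big)\le c\,v_i(x_i)-x_iw_i .$$
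The terms $-x_iw_i$ absorb the first sum in (2). Hence $\mathbb E[\mathrm{OPT}]\le(1+c)\,\mathbb E[\mathrm{SW}]=B\,\mathbb E[\mathrm{SW}]$. ∎

**Proof of Theorem 3(a).** Under complete information $x^*$ can be fixed, so take $q_i=x_i^*$. Take $c=e/(e-1)$, so that $M(c)=c-1$. For conservative bids, the right side of (2) is at most
$$(c-1)\,\mathbb E\Big[\sum_iv_i\big(\min(x_i,x_i^*)\big)+\sum_{(i,j)\in D}m_i(j)\Big]=(c-1)\,\mathbb E[\mathrm{SW}].$$
For the lower bound, Theorem 2 of [8] gives, for every $k\ge9$, an undominated pure Nash equilibrium with $\mathrm{SW}\le(1-1/e+2/k)\,\mathrm{OPT}$. ∎

## 5. Matching lower bounds for the uniform-price auction

In the following construction, a bidder does not know whether she is the *leader*, who should receive almost everything, or one of many *followers*. Bidding for more units would help her as the leader, but would only raise her price as a follower. The prior makes the second effect outweigh the first at every value scale. Uncertain supply prevents her from ending her demand just before it sets the price.

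**Proposition 8.** *Let $0<\rho<1$ and $\mu=1-\rho\ln(1+1/\rho)$, and suppose $\rho\le\mu$. There are no-overbidding pure Bayes–Nash equilibria with finite priors whose welfare ratios are, in the limit, at least*
$$1+\frac{1-\rho}{\mu}.$$
*If $\rho=\mu$, all bids can be taken undominated.*

The proposition completes the proof of Theorem 2:

- For $\rho=1/A$, we have $\mu=1/A$ and the ratio is $A$.
- For $\rho=B-2$, we have $(1+\rho)\ln(1+1/\rho)=2$. Thus $\mu=(1-\rho)/(1+\rho)>\rho$ and the ratio is $2+\rho=B$.

*Proof.* Let $Z$ have distribution function $\rho t/(1-t)$ on $[0,1/(1+\rho)]$. Direct integration gives $\mathbb E Z=\mu$.

Fix a transcendental number $r\in(1,1+\rho)$ and a positive integer $G$. Let $\beta$ be $Z$ rounded up to the set $\{r^{-1},\dots,r^{-G}\}$. Write $F$ for its distribution function and $\bar\beta$ for its mean. Then $\bar\beta>\mu$, and for $t\in[0,1]$,
$$F(t)(1-t)\le\rho t,\qquad\text{and hence}\qquad F(t)\le(1+\rho)t\le2t.\tag{3}$$

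Put $\varphi=\rho/\mu\le1$, so that $\varphi\bar\beta>\rho$. Choose integers $L>G$ and $H\ge2$ with
$$H\varphi\bar\beta\ge H\rho+3.\tag{4}$$
Put $K_0=0$, and $K_h=H^h$ for $1\le h\le H$.

**The prior.** Independently draw $\beta$, a coin with heads probability $\varphi$, and a pair $(\ell,h)\in\{1,\dots,L\}\times\{1,\dots,H\}$ with
$$\Pr[(\ell,h)]=\frac{C}{r^\ell K_h},$$
where $C$ is a normalizing constant. The supply is $K_h+1$.

There are $n=K_H+1$ ordinary bidders and one special bidder. Their roles are as follows.

- A uniformly random ordinary bidder is the *leader*. She has *level* $r^\ell$.
- On heads, a uniformly random set of $K_h$ other ordinary bidders are *followers*. Each has level $\beta r^\ell$.
- On tails, the special bidder wants one unit and values it at $K_h\beta r^\ell$.
- All remaining bidders have zero valuation.

An ordinary bidder with level $w\le r^{L-G}$ has marginal value $w$ for every unit. If $w>r^{L-G}$, she wants only one unit and values it at $w$. Bidders observe their valuations but not their roles.

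**The strategies.** An ordinary bidder with level $w$ bids $(w,0,\dots,0)$. On tails, the special bidder bids $\beta r^\ell$ on $K_h$ units and zero on the rest. Her valuation determines both numbers, because $r$ is transcendental. Bidders with zero valuation bid zero.

All these bids satisfy no-overbidding. If $\varphi=1$, tails never occurs, and all bids are undominated by Lemma 6(ii).

**Equilibrium.** Exactly $K_h+1$ marginal bids are positive, so they all win at price zero. A bidder who wants at most one unit therefore has the largest utility possible.

It remains to consider an ordinary bidder with level $w\le r^{L-G}$. By Lemma 6(i), we may write her deviation as $w\cdot a$ with $1\ge a(1)\ge a(2)\ge\cdots$. Set $a(K_H+2)=0$, and put
$$t_h=a(K_h+2)\quad(0\le h\le H),\qquad t=t_0=a(2).$$

*As a follower, she loses at least $wt$.* She faces $K_h$ bids of at least $w$. If she wins two or more units, the price is at least $w$. If she wins one, the price is at least $wt$. In all cases her utility is at most $w(1-t)$, compared with $w$ before the deviation.

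If $w<r$, she is never the leader, so she cannot gain. Assume from now on that $r\le w\le r^{L-G}$.

*As the leader,* she faces $K_h$ bids equal to $\beta w$. She can gain only by winning $1+y$ units with $1\le y\le K_h$. This requires $a(1+y)\ge\beta$, and hence $t\ge\beta$. The price is then at least $w\,a(y+2)\ge wt_h$, so her gain is at most $wy(1-t_h)$. If $y>K_{h-1}$, we also have $t_{h-1}\ge a(1+y)\ge\beta$. Since $K_{h-1}\le K_h/H$, her gain is at most
$$wK_h\Big(\frac1H\mathbf 1\{\beta\le t\}+(1-t_h)\,\mathbf 1\{\beta\le t_{h-1}\}\Big).$$

The probability that she is the leader with level $w$ and supply index $h$ is $C/(nwK_h)$. This event is independent of $\beta$. By (3), the leader states contribute at most
$$\frac Cn\Big(F(t)+\sum_{h=1}^HF(t_{h-1})(1-t_h)\Big)\le\frac Cn\Big(2t+\sum_{h=1}^H\big(\rho t_{h-1}+t_{h-1}-t_h\big)\Big)\le\frac Cn(H\rho+3)\,t$$
to her expected gain.

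Now let $z$ be in the support of $\beta$. Then $w/z=r^\ell$ for some $\ell\in\{1,\dots,L\}$. The probability that she is a follower with level $w$, supply index $h$ and $\beta=z$ is
$$\frac{Cz}{wK_h}\cdot\Pr[\beta=z]\cdot\varphi\cdot\frac{K_h}n .$$
Summing over $h$ and $z$ shows that the follower states contribute an expected loss of at least $(C/n)H\varphi\bar\beta\,t$. By (4), the deviation is not profitable.

**Welfare.** In every state, $\mathrm{SW}=r^\ell(K_h\beta+1)$. Thus
$$\mathbb E[\mathrm{SW}]\le CLH\,(\bar\beta+1/H).$$
When $\ell\le L-G$, we can give $K_h$ units to the leader and one unit to the special bidder. Thus
$$\mathbb E[\mathrm{OPT}]\ge C(L-G)H\,\big(1+(1-\varphi)\bar\beta\big).$$
Let $L,H\to\infty$. Then let $r\to1$ and $G\to\infty$ with $r^{-G}\to0$, so that $\bar\beta\to\mu$. The ratio of the two bounds tends to $(1+\mu-\rho)/\mu$. ∎

**Proof of Theorem 3(c).** Use the same construction with $\varphi=1$ and a single number $K$ in place of the numbers $K_h$. The supply is now fixed at $K+1$, and there are $n=K+1$ ordinary bidders.

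Put $\rho=1/A_0$, and let $Z$ have density $\rho/(1-z)$ on $[0,1-e^{-A_0}]$. Then
$$\mathbb EZ=1-\rho(1-e^{-A_0})=\rho .$$
Round $Z$ up to $\beta$ as before, with $r$ close to $1$.

A leader who wins extra units pays at least $\beta w$ per unit, so her gain is at most $wK(1-\beta)\mathbf 1\{\beta\le t\}$. Moreover,
$$\mathbb E\big[(1-\beta)\mathbf 1\{\beta\le t\}\big]\le\mathbb E\big[(1-Z)\mathbf 1\{Z\le t\}\big]\le\rho t .$$
The leader states therefore contribute a gain of at most $(C/n)\rho t$. The follower states contribute a loss of at least $(C/n)\bar\beta t\ge(C/n)\rho t$. So the profile is an equilibrium.

Its welfare ratio is at least $(1-G/L)/(\bar\beta+1/K)$, which can be made arbitrarily close to $1/\rho=A_0$. ∎

## 6. Uniform pricing versus pay-as-bid pricing

**Proof of Theorem 3(b).** We modify the tight complete-information example of [8]. Let $k$ be a large multiple of $4$. Put $q=\lfloor k/e\rfloor$ and $g(y)=1-q/y$. There are three bidders, and only the first has a random valuation.

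- Bidder 1 is *high* with probability $0.99$, and then has marginal value $1$ for every unit. Otherwise she is *low*, with marginal value $1/10$ for $q$ units and $0$ afterwards.
- Bidder 2 has marginal values $g(k),g(k-1),\dots,g(3k/4+1)$, followed by $1/2$ for every further unit. These are non-increasing because $1-4/(3e)>1/2$.
- Bidder 3 has marginal values $g(3k/4),\dots,g(q+1)$, followed by zeros.

They bid truthfully on their first $q$, $k/4$ and $3k/4-q$ units respectively, and bid zero afterwards. These bids are undominated by Lemma 6(ii). Exactly $k$ marginal bids are positive, so the price is zero.

**Bidders 1 and 3.** Bidder 3 and the low type of bidder 1 receive their largest possible value for free. If the high type wins $y>q$ units, the price is at least $g(y)$. Her utility is then at most $y(1-g(y))=q$, which she already earns.

**Bidder 2.** Fix a deviation. Let $p$ and $p'$ be the resulting prices in the high and low states, so $p\ge p'$. Let $\Delta$ and $\Delta'$ be her corresponding gains. We claim that
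$$\Delta\le-kp/16.\tag{5}$$

If $p=0$, all positive opposing bids win. She then wins at most $k/4$ units, and (5) holds. If $p>0$, no zero bid wins, so she wins $k/4+z$ units for some $z\ge0$, and
$$\Delta=z(1/2-p)-kp/4 .$$
This gives (5) when $z=0$ or $p\ge1/2$. Otherwise, the $z$ displaced bids belong to bidder 3, so $p\ge g(q+z)$. Equivalently, $z(1-p)\le qp$. Hence
$$\Delta\le\frac{qp}2-\frac{kp}4\le-\Big(\frac14-\frac1{2e}\Big)kp\le-\frac{kp}{16},$$
which proves (5).

If $p'<1/10$, all positive bids of bidder 1 win in the low state. Raising them does not change the outcome, so $\Delta'=\Delta\le0$. If $p'\ge1/10$, then (5) gives $\Delta\le-k/160$, while $\Delta'\le3k/8$ always. The expected gain is then at most
$$-0.99\cdot\frac k{160}+0.01\cdot\frac{3k}8<0 .$$
So the profile is an equilibrium.

**Welfare.** As $k\to\infty$, we have $k^{-1}\sum_{q<y\le k}g(y)\to1-2/e$. In the high state, $\mathrm{OPT}=k$ and $\mathrm{SW}/k\to1-1/e$. In the low state, $\mathrm{OPT}\ge k/2$, while
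$$\frac{\mathrm{SW}}k\to1-\frac2e+\frac1{10e}<0.302<\frac12\Big(1-\frac1e\Big).$$
The low state has fixed positive probability. Thus $\mathbb E[\mathrm{SW}]<(1-1/e)\,\mathbb E[\mathrm{OPT}]$ for large $k$. ∎

The pay-as-bid auction has the same allocation rule as the uniform-price auction, but charges each bidder her winning bids.

**Corollary 9.** *Even in undominated bids, the Bayesian PoA of the uniform-price auction is strictly larger than that of the pay-as-bid auction. This holds for independent valuations with fixed supply, for correlated valuations with fixed supply, and for general priors.*

*Proof.* By Theorem 3(b), it suffices to show that pay-as-bid has PoA at most $e/(e-1)$ under every prior. This is proved in [3] for independent valuations and fixed supply. We recall the standard argument in a form that covers all priors.

Let $\theta=1-1/e$. Let bidder $i$ deviate to $t\,m_i$, where $t$ has density $1/(1-t)$ on $[0,\theta]$. Averaged over $t$, her utility is
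$$\sum_{j\le k}\big(\theta m_i(j)-\tau_i(j)\big)^+\ \ge\ \theta\,v_i(x_i^*)-\sum_{j\le x_i^*}\tau_i(j).$$
Each $\tau_i(j)$ is at most the $j$-th lowest winning bid, and $\sum_ix_i^*=k$. So $\sum_i\sum_{j\le x_i^*}\tau_i(j)$ is at most the revenue. Summing the equilibrium conditions gives $\mathbb E[\mathrm{SW}]\ge\theta\,\mathbb E[\mathrm{OPT}]$. ∎

The loss beyond $e/(e-1)$ depends on bidders being able to bid differently for different units. Suppose instead that bidder $i$ has a constant marginal value up to a public cap $d_i$, and must submit one conservative price for all $d_i$ units. The uniform-price auction is then a greedy polymatroid auction with $f(S)=\min(k,\sum_{i\in S}d_i)$. Theorem 1 restores the guarantee $1-1/e$ under every prior on values and supply.

## References

1. G. Birmpas, E. Markakis, O. Telelis, A. Tsikiridis. Tight welfare guarantees for pure Nash equilibria of the uniform price auction. *Theory of Computing Systems* 63, 2019.
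2. I. Caragiannis, C. Kaklamanis, P. Kanellopoulos, M. Kyropoulou, B. Lucier, R. Paes Leme, É. Tardos. Bounding the inefficiency of outcomes in generalized second price auctions. *Journal of Economic Theory* 156, 2015. arXiv:1201.6429.
3. B. de Keijzer, E. Markakis, G. Schäfer, O. Telelis. Inefficiency of standard multi-unit auctions. *ESA* 2013. arXiv:1303.1646.
4. J. Hartline, D. Hoy, S. Taggart. Price of anarchy for auction revenue. *EC* 2014. arXiv:1404.5943.
5. D. Hoy, S. Taggart, Z. Wang. A tighter welfare guarantee for first-price auctions. *STOC* 2018. arXiv:1803.06707.
6. T. Kroll, G. Schäfer, A. Tsikiridis. Tight liquid welfare guarantees for auctions with budgets. arXiv:2609.39532, 2026.
7. B. Lucier, R. Paes Leme. GSP auctions with correlated types. *EC* 2011.
8. E. Markakis, O. Telelis. On the inefficiency of the uniform price auction. arXiv:1211.1860, 2012.
9. R. Paes Leme, É. Tardos. Pure and Bayes–Nash price of anarchy for generalized second price auction. *FOCS* 2010.
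10. V. Syrgkanis. *Efficiency of Mechanisms in Complex Markets.* PhD thesis, Cornell University, 2014.
11. V. Syrgkanis, É. Tardos. Composable and efficient mechanisms. *STOC* 2013.
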